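\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\io}{\int_\Omega}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\D}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{nb}{Remark}[section]

\title{\bf The blow-up rate for a subcritical heat equation with a general nonlinearity in an arbitrary domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Dirichlet problem for the equation
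$$\partial_tu-\dv(A(x)\nabla u)=f(x,u),\quad (x,t)\in\Omega\times(0,T),\qquad(1)$$
where $\Omega$ is any open subset of $\R^N$ and $A$ is symmetric, measurable and uniformly elliptic. The nonlinearity satisfies the Ambrosetti--Rabinowitz condition and has a Sobolev subcritical growth index. It need not be close to a power, nor regularly varying. We first construct a Lyapunov functional from a Gaussian weight much wider than the heat kernel. We then deduce that every blow-up solution of (1), whatever its sign, grows at the rate of the associated ODE, with a constant independent of the solution and of the domain. This extends the theorem of Hamza and Zaag for $|u|^{p-1}u\log^a(2+u^2)$ in $\R^N$, and that of Miura, Takahashi and Zhanpeisov for $|u|^{p-1}u$ in smooth domains. For the Laplacian in $\R^N$ or in a smooth bounded domain, and a regularly varying $f$, we also find the exact constant.
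\end{abstract}

\section{Introduction}

\subsection{Motivation of the problem}

We are interested in the growth, near the blow-up time, of the solutions of
\begin{equation}\label{gen}
\left\{
\begin{array}{ll}
\partial_tu=\dv(A(x)\nabla u)+f(x,u),& (x,t)\in\Omega\times(0,T),\\[2pt]
u=0,& (x,t)\in\partial\Omega\times(0,T),\\[2pt]
u(\cdot,0)=u_0\in L^\infty(\Omega).
\end{array}\right.
\end{equation}
Here $\Omega$ is any nonempty open subset of $\R^N$, $N\ge1$, possibly $\R^N$ itself. The matrix $A(x)$ is symmetric and measurable, and for some $K\ge1$,
\begin{equation}\label{ell}
K^{-1}|\xi|^2\le A(x)\xi\cdot\xi\le K|\xi|^2,\qquad x\in\Omega,\ \xi\in\R^N.
\end{equation}
The function $f$ is measurable in $x$ and continuous in $u$. We put $F(x,u)=\int_0^uf(x,v)\dd v$, and $p_S=\frac{N+2}{N-2}$ if $N\ge3$, $p_S=\infty$ if $N\le2$.

The model to keep in mind is a function $f=f(u)$ such that $F(u)>0$ for large $|u|$, the ratio $F(u)/F(-u)$ stays between two positive constants as $u\to\infty$, and
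\begin{equation}\label{model}
2<\liminf_{|u|\to\infty}\frac{uf(u)}{F(u)}\le\limsup_{|u|\to\infty}\frac{uf(u)}{F(u)}<p_S+1.
\end{equation}
Our actual assumptions are weaker (see Lemma \ref{lemmodel}). We suppose that there are exponents $1<p_1\le p_2<p_S$ and a continuous function $h:[0,\infty)\to[0,\infty)$, with $h(1)=1$, such that
\begin{equation}\label{Hh}
\lambda^{p_1-1}h(z)\le h(\lambda z)\le K\lambda^{p_2-1}h(z),\qquad z\ge0,\ \lambda\ge1,
\end{equation}
and such that, for all $x\in\Omega$ and $u\in\R$,
\begin{gather}
|f(x,u)|\le K\big(1+|u|h(|u|)\big),\qquad F(x,u)\ge K^{-1}u^2h(|u|)-K,\label{Hf}\\
uf(x,u)\ge(p_1+1)F(x,u)-K.\label{AR}
\end{gather}
Thus $h(|u|)$ gives the size of $f(x,u)/u$, and \eqref{AR} is the Ambrosetti--Rabinowitz condition. Conditions \eqref{ell} and \eqref{Hh}--\eqref{AR} are in force throughout the paper. A constant is called \emph{structural} if it depends only on $N$, $K$, $p_1$ and $p_2$.

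\medskip

Since $\Omega$ and $A$ are not smooth, we work with mild solutions. Let $S(t)$ be the Dirichlet semigroup of $\dv(A\nabla)$ (see Appendix \ref{appA}). A \emph{solution on $[0,T)$} is a measurable function $u$ such that $\|u(t)\|_\infty$ is bounded on $[0,T']$ for each $T'<T$ and
\begin{equation}\label{duh}
u(t)=S(t)u_0+\int_0^tS(t-s)f(\cdot,u(s))\dd s,\qquad 0\le t<T.
\end{equation}
If $f$ is locally Lipschitz in $u$, uniformly in $x$, there is a unique maximal solution, which is the usual classical one when $\Omega$, $A$ and $f$ are smooth. We say that $u$ \emph{blows up} at $T<\infty$ if $\|u(t)\|_\infty$ is unbounded on $[0,T)$.

By \eqref{Hh}, $h$ is an increasing bijection of $[0,\infty)$, so that we may define
\begin{equation}\label{psi}
\psi(\tau)=h^{-1}(1/\tau),\qquad\tau>0.
\end{equation}
In the model case, $\psi(T-t)$ is comparable, as $t\to T$, to the positive solution of the ODE
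\begin{equation}\label{ode}
v_T'=f(v_T),\qquad v_T(T)=\infty
\end{equation}
(see Lemma \ref{lemmodel}). Accordingly, a blow-up solution is of Type I if $\|u(t)\|_\infty/\psi(T-t)$ remains bounded as $t\to T$, and of Type II otherwise.

\medskip

Let us review what is known when $A=I$. For $f(u)=|u|^{p-1}u$ with $1<p<p_S$, Giga and Kohn \cite{GK} showed that blow-up is of Type I in convex domains, provided that $u\ge0$ or $p<\frac{3N+8}{3N-4}$. Giga, Matsui and Sasayama \cite{GMS1,GMS2} removed this proviso. In non-convex domains, the case $u\ge0$ follows from the Liouville theorem of Quittner \cite{Q21} and the work of Pol\'a\v cik, Quittner and Souplet \cite{PQS}. Sign-changing solutions were treated only recently, by Miura, Takahashi and Zhanpeisov \cite{MTZ}, in uniformly $C^{2+\alpha}$ domains. For $p=p_S$, Type II blow-up does occur, see for instance Schweyer \cite{Sch}.

\medskip

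Much less is known without scale invariance. Nguyen \cite{V} dealt with logarithmically small perturbations of the pure power. Hamza and Zaag \cite{HZ} then proved the Type I estimate in $\R^N$, for solutions of any sign, when
\begin{equation}\label{log}
f(u)=|u|^{p-1}u\log^a(2+u^2),\qquad 1<p<p_S,\quad a\in\R,
\end{equation}
with a constant depending on the solution. They observed that one may add a term of size $|u|^p\log^b(2+u^2)$ if $b<a-1$, and left open the range $a-1\le b<a$.

For \emph{nonnegative} solutions in $\R^N$ or in uniformly $C^2$ domains, Souplet \cite{S} obtained universal Type I bounds for every regularly varying $f$ of index $p\in(1,p_S)$. He also allowed oscillating exponents, if the oscillation is small enough or if $f$ grows no faster than $u^{1+2/N}$. Quittner and Souplet \cite{QS} extended this approach to systems. It rests on Liouville theorems which are false for sign-changing solutions, and it is pointed out in \cite{QS} that it is unclear whether the method of \cite{HZ} can reach all regularly varying nonlinearities. Let us also mention \cite{FK}, on radial solutions with supercritical non-homogeneous nonlinearities, and \cite{FII}, on the local behavior of nonnegative solutions which are known to be of Type I.

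\medskip

The results on sign-changing solutions in \cite{GK,GMS1,GMS2,MTZ,V,HZ} all start from the Giga--Kohn monotonicity formula. Each departure from the pure power in a convex domain creates an error term in that formula, and this error has to be integrable in the logarithmic time $-\log(T-t)$. One may therefore ask whether Type I blow-up really depends on this structure.

We show that it does not. The gradient structure, superlinearity and subcriticality, in the form \eqref{Hh}--\eqref{AR}, are enough, for any domain and any coefficients.

\subsection{Strategy of the proof}

Fix $x_0\in\R^N$ and write $\tau=T-t$. In a ball of radius $\sqrt\tau$, the energy of a function of amplitude $\psi(\tau)$ is expected to be of size
\begin{equation}\label{mu}
\mu(\tau)=\tau^{\frac N2-1}\psi(\tau)^2.
\end{equation}
Subcriticality means that
\begin{equation}\label{nu}
\nu:=\frac1{p_2-1}-\frac{N-2}4>0,
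\end{equation}
and this forces $\mu(\tau)$ to grow at least like $\tau^{-2\nu}$ as $\tau\to0$. There is thus no need for an exact monotonicity formula at the level $\mu(\tau)$. It is enough to know that the energy of a shrinking ball does not increase, up to an error of order $\mu(\tau)$, and one can even afford to lose a factor $\tau^{-\nu}$. For this purpose we replace the backward heat kernel by the weight
\begin{equation}\label{rho}
\rho(x,t)=\tau^\nu\exp\Big(-\eps\frac{|x-x_0|^2}{\tau}\Big),
\end{equation}
where $\eps>0$ is a small structural constant, given in \eqref{const}. The energy flux into the weighted region is of order $\eps^2$, whereas the gain due to the shrinking of $\rho$ is of order $\eps$. The proof then has two steps.

\smallskip\noindent
-- Step 1: we turn this remark into a Lyapunov functional. Together with a blow-up criterion, it bounds the energy and the dissipation by $C\mu(r)$ in every small parabolic cylinder of duration $r$ that is not too close to the initial and final times.

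\smallskip\noindent
-- Step 2: we consider a peak of height $\psi(\ell)$, with $\ell$ much smaller than $T-t$. Its energy is at least of order $\mu(\ell)$. The dissipation bound at a much larger scale shows that the peak persists for a time much longer than $\ell$. This contradicts the energy bound at an intermediate scale.

\smallskip

Several ingredients are borrowed. Combining the multipliers $\partial_tu$ and $u$, and bounding the energy from below by a blow-up argument, goes back to Levine \cite{L} and Giga and Kohn \cite{GK}, and is also the basis of \cite{GMS1,HZ}. Slowly varying weights are a classical way to control the energy flux in extended gradient systems, see \cite{GS}. The idea that a peak with little dissipation is almost stationary is due to Giga \cite{G}, and energy estimates on successive scales are central in \cite{Q21}. What appears to be new is the use of the weight \eqref{rho} and the comparison of scales in Step 2. They replace both the monotonicity formula and the bootstrap argument of \cite{GMS1,HZ,MTZ}.

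\medskip

Our results involve the following quantities:
\begin{align}
E(t)&=\io\Big(\frac12A\nabla u\cdot\nabla u-F(x,u)\Big)\rho\dx,\label{E}\\
m(r)&=r^{\nu}\mu(r)+r^{\nu+\frac N2},\qquad r>0,\label{m}\\
L(t)&=E(t)+C_0\int_1^{T-t}m(r)\frac{\mathrm dr}r,\label{L}
\end{align}
where $C_0$ is a large structural constant. In the similarity variables $y=(x-x_0)/\sqrt\tau$ and $w=u/\psi(\tau)$, the quotient $E/(\tau^\nu\mu(\tau))$ is the energy of $w$ with the weight $e^{-\eps|y|^2}$ in place of $e^{-|y|^2/4}$. We keep the original variables, in which $\Omega$ and $A$ do not move.

The first theorem plays the role of \cite[Theorem 1]{HZ}.

\begin{thm}[A Lyapunov functional]\label{t1}
There are structural constants $\eps,c_0,C_0>0$ with the following property. For every solution $u$ of \eqref{gen} on $[0,T)$, $T<\infty$, and every $x_0\in\R^N$, the function $L$ is locally absolutely continuous on $(0,T)$, and for a.e.\ $t$,
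\begin{equation}\label{lyap}
L'(t)\le-\frac12\io(\partial_tu)^2\rho\dx-\frac{c_0}{T-t}\io\big(|\nabla u|^2+u^2h(|u|)\big)\rho\dx.
\end{equation}
\end{thm}

From this we derive our main result.

\begin{thm}[Blow-up rate for equation \eqref{gen}]\label{t2}
There are structural constants $c_*,C_*>0$ and, for each $R\ge1$, a constant $M=M(N,K,p_1,p_2,R)$ such that every solution of \eqref{gen} on $[0,T)$ with $T\le R$ and $\|u_0\|_\infty\le R$ satisfies
\begin{equation}\label{main}
\|u(t)\|_\infty\le C_*\,\psi(T-t)+M,\qquad0\le t<T.
\end{equation}
If $u$ blows up at time $T$, then
\begin{equation}\label{two}
c_*\le\liminf_{t\to T}\frac{\|u(t)\|_\infty}{\psi(T-t)}\le\limsup_{t\to T}\frac{\|u(t)\|_\infty}{\psi(T-t)}\le C_*.
\end{equation}
In particular, all blow-up solutions are of Type I.
\end{thm}

For regularly varying nonlinearities, Theorem \ref{t2} and the Liouville theorem of Merle and Zaag \cite{MZ} give the exact constant.

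\begin{thm}[Exact blow-up rate]\label{t3}
Let $A=I$, and let $\Omega$ be $\R^N$ or a smooth bounded domain. Let $f=f(u)$ be continuous, positive for large $u>0$, and such that, for some $p\in(1,p_S)$,
\begin{equation}\label{RV}
\lim_{\lambda\to+\infty}\frac{f(\lambda z)}{f(\lambda)}=|z|^{p-1}z\qquad\text{for all }z\ne0.
\end{equation}
Then every solution of \eqref{gen} which blows up at time $T$ satisfies $\|u(t)\|_\infty/v_T(t)\to1$ as $t\to T$, where $v_T$ is given by \eqref{ode}.
\end{thm}

\begin{nb}
Condition \eqref{RV} holds for the nonlinearity \eqref{log} plus any continuous term which is $o(|u|^p\log^a|u|)$ at infinity. This covers the whole range $b<a$, and answers the question left open in \cite{HZ}. In this case, Theorem \ref{t3} reads
$$\|u(t)\|_\infty\sim\big(2^{-a}(p-1)^{a-1}\big)^{\frac1{p-1}}(T-t)^{-\frac1{p-1}}|\log(T-t)|^{-\frac a{p-1}}.$$
\end{nb}

\begin{nb}
Here are further nonlinearities covered by Theorem \ref{t2}. The formulas for $F$ are meant for large $|u|$.
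\begin{itemize}
\item $F(u)=|u|^{p+1+b\sin\log\log|u|}$, with $1<p-\sqrt2|b|$ and $p+\sqrt2|b|<p_S$. This function satisfies \eqref{model} and oscillates between two different powers.
\item $F(u)=|u|^{p+1}\big(2+\sin(b\log|u|)\big)$, with $1<p<p_S$ and $|b|<\sqrt3(p-1)$. Here $h(z)=z^{p-1}$, and $uf(u)/F(u)$ may exceed $p_S+1$ for arbitrarily large $u$.
\item $V(x)f(u)$, where $f$ is admissible and $V$ is measurable and lies between two positive constants.
\end{itemize}
To our knowledge, Theorem \ref{t2} is new under \eqref{model} even for nonnegative solutions in $\R^N$. It is also new for sign-changing solutions with $f(u)=|u|^{p-1}u$ when $\Omega$ or $A$ is rough.
\end{nb}

\begin{nb}
One cannot take $p_2=p_S$, by \cite{Sch}. Unlike in \cite{S}, the constant $M$ must depend on $u_0$, since the pure power equation in $\R^N$ has periodic sign-changing steady states of any amplitude. Our assumptions require $f$ to have comparable sizes at $+\infty$ and $-\infty$, and we make no claim otherwise. However, \eqref{Hf} and \eqref{AR} are used only at the values taken by $u$, so this is no restriction for nonnegative solutions.
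\end{nb}

\begin{nb}
The proofs of Theorems \ref{t1} and \ref{t2} do not use the order of $\R$. They apply to gradient systems, where $u$ takes values in $\R^k$ and $f=\nabla_uF$, if products of vectors are read as scalar products.
\end{nb}

In Section \ref{s2}, we prove Theorem \ref{t1} and deduce a bound on the local energy. Section \ref{s3} contains the proofs of Theorems \ref{t2} and \ref{t3}. The linear theory which justifies our computations is in Appendix \ref{appA}, and some elementary inequalities are collected in Appendix \ref{appB}.

\medskip

The letters $C$ and $c$ stand for positive structural constants, and $M$ for constants which depend on $R$ as well. They may change from one occurrence to the next, unless they carry an index. We write $\|\cdot\|_\infty$ for the norm of $L^\infty(\Omega)$, $|\xi|_A^2=A(x)\xi\cdot\xi$, and $\mathbf B(x_0,r)$ for the open ball with center $x_0$ and radius $r$.

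\section{A bound on the local energy for equation \eqref{gen}}\label{s2}

For $R\ge1$, put
\begin{equation}\label{t1def}
t_1=t_1(R)=\frac1{8K^2(R+1)^{p_2}}.
\end{equation}
The goal of this section is the following estimate. Theorem \ref{t1} will be proved on the way.

\begin{prop}\label{propmain}
For each $R\ge1$, there exists $r_0=r_0(N,K,p_1,p_2,R)\in(0,\frac12]$ with the following property. Let $u$ be a solution on $[0,T)$ with $T\le R$ and $\|u_0\|_\infty\le R$. If $x_0\in\R^N$, $0<r\le r_0$ and $t_1\le t'\le T-2r$, then
\begin{equation}\label{local}
\int_{t'}^{t'+r}\!\!\int_{\Omega\cap\mathbf B(x_0,\sqrt r)}\Big((\partial_tu)^2+\frac{|\nabla u|^2+u^2h(|u|)}r\Big)\dx\dd t\le C\mu(r),
\end{equation}
where $C$ is structural.
\end{prop}

We fix once and for all
\begin{equation}\label{const}
\theta=\frac{p_1+3}2,\qquad\gamma=\frac{p_1-1}{8K},\qquad\eps=\frac\gamma{16K\theta}.
\end{equation}
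Given a solution $u$ on $[0,T)$, $T<\infty$, and a point $x_0\in\R^N$, we set
$$e=\frac12|\nabla u|_A^2-F(x,u),\qquad\D=|\nabla u|_A^2+u^2h(|u|),\qquad\sigma=\nu+\eps\frac{|x-x_0|^2}\tau.$$
Then $\sigma\ge\nu$, and the weight \eqref{rho} satisfies
\begin{equation}\label{weight}
\partial_t\rho=-\frac\sigma\tau\rho,\qquad\nabla\rho=-\rho\nabla\sigma,\qquad|\nabla\sigma|_A^2\le\frac{4K\eps\sigma}\tau.
\end{equation}
Moreover, for each $k\ge0$, a change of variables gives
\begin{equation}\label{moments}
\Big(1+\frac{\psi(\tau)^2}\tau\Big)\io\sigma^k\rho\dx\le C(k)\,m(\tau).
\end{equation}
We apply \eqref{B6} with $B=\sigma/\eta$, multiply by $\eta\sigma^j\rho$ and use \eqref{moments}. This yields, for all $\eta>0$ and $j\in\{0,1\}$,
\begin{equation}\label{absorb}
\frac1\tau\io u^2\sigma^{j+1}\rho\dx\le\eta\io u^2h(|u|)\sigma^j\rho\dx+C(\eta)\,m(\tau).
\end{equation}

\subsection{Classical energy estimates}

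We now test the equation against $\partial_tu$ and against $u$. Both computations are justified by Lemma \ref{lemlin}, applied on $[0,T']$ for any $T'<T$, with $g=f(x,u)$.

\begin{lem}\label{lemE}
The function $E$ is locally absolutely continuous on $(0,T)$, and for a.e.\ $t$,
\begin{equation}\label{dE}
E'(t)\le-\frac34\io(\partial_tu)^2\rho\dx+\frac\gamma{4\theta\tau}\io|\nabla u|_A^2\sigma\rho\dx-\frac1\tau\io e\,\sigma\rho\dx.
\end{equation}
\end{lem}

\begin{proof}
For a.e.\ $x$, the function $u(x,\cdot)$ is locally absolutely continuous, so that $\partial_tF(x,u)=f(x,u)\partial_tu$. Hence \eqref{id2} with $\chi=\rho$, together with \eqref{weight}, gives
$$E'(t)=-\io(\partial_tu)^2\rho\dx+\io\partial_tu\,(A\nabla u\cdot\nabla\sigma)\rho\dx-\frac1\tau\io e\,\sigma\rho\dx.$$
By \eqref{weight} and the choice of $\eps$ in \eqref{const},
$$|\partial_tu\,(A\nabla u\cdot\nabla\sigma)|\le\frac14(\partial_tu)^2+|\nabla u|_A^2|\nabla\sigma|_A^2\le\frac14(\partial_tu)^2+\frac\gamma{4\theta\tau}|\nabla u|_A^2\sigma.$$
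This proves Lemma \ref{lemE}.
\end{proof}

\begin{nb}
There is no boundary term in \eqref{dE}, because the domain is fixed and $\partial_tu$ vanishes on $\partial\Omega$. This is why the geometry of $\Omega$ plays no role. On the other hand, $e$ has no sign. The next lemma shows that the last term in \eqref{dE} is nevertheless a good one.
\end{nb}

\begin{lem}\label{lemJ}
For $j\in\{0,1\}$ and a.e.\ $t\in(0,T)$,
\begin{equation}\label{virial}
\gamma\io\D\,\sigma^j\rho\dx\le\theta\io e\,\sigma^j\rho\dx+\io u\,\partial_tu\,\sigma^j\rho\dx+Cm(\tau).
\end{equation}
\end{lem}

\begin{proof}
From \eqref{AR}, \eqref{Hf} and \eqref{const}, we have the pointwise inequality
$$\theta e+uf(x,u)-|\nabla u|_A^2\ge\frac{p_1-1}4|\nabla u|_A^2+\frac{p_1-1}2F(x,u)-K\ge2\gamma\D-C.$$
Let $\chi=\sigma^j\rho$. By \eqref{id1} and \eqref{moments}, it follows that
\begin{equation}\label{vir1}
\theta\io e\chi\dx+\io u\,\partial_tu\,\chi\dx\ge2\gamma\io\D\chi\dx-\io u\,A\nabla u\cdot\nabla\chi\dx-Cm(\tau).
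\end{equation}
Since $\nabla\chi=(j/\sigma-1)\chi\nabla\sigma$ and $\sigma\ge\nu$, we get from \eqref{weight}
$$|u\,A\nabla u\cdot\nabla\chi|\le\gamma|\nabla u|_A^2\chi+\frac C\tau u^2\sigma\chi.$$
By \eqref{absorb} with $\eta$ small, the integral of the right-hand side is at most $\gamma\io\D\chi\dx+Cm(\tau)$. Inserting this in \eqref{vir1}, we obtain \eqref{virial}.
\end{proof}

\subsection{Existence of a decreasing functional}

Lemmas \ref{lemE} and \ref{lemJ} are all we need for the first theorem.

\begin{proof}[Proof of Theorem \ref{t1}]
Lemma \ref{lemJ} with $j=1$ gives
\begin{equation}\label{p1}
-\frac1\tau\io e\,\sigma\rho\dx\le-\frac\gamma{\theta\tau}\io\D\,\sigma\rho\dx+\frac1{\theta\tau}\io u\,\partial_tu\,\sigma\rho\dx+C\frac{m(\tau)}\tau.
\end{equation}
By Young's inequality, and \eqref{absorb} with $j=1$ and $\eta=\gamma\theta/4$,
\begin{align}
\frac1{\theta\tau}\io u\,\partial_tu\,\sigma\rho\dx&\le\frac14\io(\partial_tu)^2\rho\dx+\frac1{\theta^2\tau^2}\io u^2\sigma^2\rho\dx\nonumber\\
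&\le\frac14\io(\partial_tu)^2\rho\dx+\frac\gamma{4\theta\tau}\io u^2h(|u|)\sigma\rho\dx+C\frac{m(\tau)}\tau.\label{p2}
\end{align}
Combining \eqref{dE}, \eqref{p1} and \eqref{p2}, we find a structural constant $C_0$ such that
$$E'(t)\le-\frac12\io(\partial_tu)^2\rho\dx-\frac{3\gamma}{4\theta\tau}\io\D\,\sigma\rho\dx+C_0\frac{m(\tau)}\tau.$$
Now $L'=E'-C_0m(\tau)/\tau$ and $\sigma\ge\nu$. In view of \eqref{ell}, estimate \eqref{lyap} holds with $c_0=3\gamma\nu/(4\theta K)$.
\end{proof}

Next, we show that a very negative energy would make the solution blow up before time $T$.

\begin{prop}\label{proplow}
If $t\in(0,T)$ and $T-t\le1$, then $E(t)\ge-Cm(T-t)$.
\end{prop}

\begin{proof}
Let $I(t)=\frac12\io u^2\rho\dx$. By \eqref{weight}, and by \eqref{virial} and \eqref{absorb} with $j=0$,
$$I'=\io u\,\partial_tu\,\rho\dx-\frac1{2\tau}\io u^2\sigma\rho\dx\ge-\theta E+\frac\gamma2\io u^2h(|u|)\rho\dx-Cm(\tau).$$
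Put $q=\frac{p_1+1}2>1$, $\psi=\psi(\tau)$ and $m=m(\tau)$. By \eqref{moments}, $\io\rho\dx\le C\tau m/\psi^2$. Therefore \eqref{B5} and H\"older's inequality give
$$\io u^2h(|u|)\rho\dx\ge\frac{\psi^2}\tau\Big(\frac{2I}{\psi^2}\Big)^q\Big(\io\rho\dx\Big)^{1-q}-Cm\ge c\,m\Big(\frac I{\tau m}\Big)^q-Cm.$$
We thus have
\begin{equation}\label{dI}
I'\ge-\theta E-Cm+c\,m\Big(\frac I{\tau m}\Big)^q.
\end{equation}
Fix $t_0\in(0,T)$ with $\tau_0=T-t_0\le1$, and write $m_0=m(\tau_0)$ and $E(t_0)=-Bm_0$. For $t\in[t_0,t_0+\tau_0/2]$, the number $m(\tau)$ is comparable to $m_0$ by \eqref{B4}. Since $L$ is nonincreasing,
$$E(t)\le E(t_0)+C_0\int_\tau^{\tau_0}m(r)\frac{\mathrm dr}r\le(C-B)m_0.$$
By \eqref{dI}, the nonnegative function $Y(\zeta)=I(t_0+\zeta\tau_0)/(\tau_0m_0)$ then satisfies
$$Y'\ge\theta B-C_1+c_1Y^q\qquad\text{a.e.\ on }[0,\tfrac12].$$
If $\theta B>C_1$, this implies
$$\frac12\le\int_0^\infty\frac{\mathrm dz}{\theta B-C_1+c_1z^q}.$$
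The right-hand side tends to $0$ as $B\to\infty$. Hence $B$ is bounded above by a structural constant, which proves Proposition \ref{proplow}.
\end{proof}

\subsection{Proof of Proposition \ref{propmain}}

We start with a consequence of \eqref{duh}, which will also be used in Section \ref{s3}. Let $\bar f$ be a positive, continuous and nondecreasing function with $|f(x,z)|\le\bar f(|z|)$, for instance $\bar f(z)=K(1+zh(z))$. Since $S(t)$ is a contraction semigroup on $L^\infty(\Omega)$,
\begin{equation}\label{step}
\|u(t)-S(t-t')u(t')\|_\infty\le(t-t')\,\bar f\Big(\sup_{t'\le s\le t}\|u(s)\|_\infty\Big),\qquad0\le t'\le t<T.
\end{equation}
It follows that, for any $t_0\in[0,T)$, the function $\NN(t)=\sup_{t_0\le s\le t}\|u(s)\|_\infty$ is locally Lipschitz on $[t_0,T)$, with
\begin{equation}\label{dN}
\NN'\le\bar f(\NN)\qquad\text{a.e.}
\end{equation}
By \eqref{Hh}, we have $K(1+zh(z))\le2K^2(R+1)^{p_2}$ for $z\le R+1$. So, if $\|u_0\|_\infty\le R$, then \eqref{dN} and \eqref{t1def} give
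\begin{equation}\label{layer}
\|u(t)\|_\infty\le R+1\qquad\text{for all }t\in[0,2t_1]\cap[0,T).
\end{equation}

\begin{proof}[Proof of Proposition \ref{propmain}]
The restriction of $u$ to $[0,t'+2r)$ is a solution, so we may assume that $T=t'+2r$. We use the functionals $E$ and $L$ attached to $x_0$ and to this value of $T$.

Since $T\le R$, we have $\rho\le R^\nu e^{R/(4\eps)}e^{-|x-x_0|}$. By \eqref{layer} and estimate \eqref{smooth} on $[0,t_1]$, we obtain $\io|\nabla u(t_1)|^2\rho\dx\le M$. As $F\ge-K$, it follows that $E(t_1)\le M$. The monotonicity of $L$, together with \eqref{B3} and \eqref{B4}, now gives
$$E(t')\le E(t_1)+C_0\int_{2r}^Rm(z)\frac{\mathrm dz}z\le M+Cm(r).$$
Here we used that $m(z)\le2z^{\nu+N/2}$ for $z\ge1$. On the other hand, $E(t'+r)\ge-Cm(r)$ by Proposition \ref{proplow}. Therefore,
\begin{equation}\label{drop}
L(t')-L(t'+r)=E(t')-E(t'+r)+C_0\int_r^{2r}m(z)\frac{\mathrm dz}z\le M+Cm(r).
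\end{equation}
On $\mathbf B(x_0,\sqrt r)\times[t',t'+r]$, we have $r\le\tau\le2r$ and $\rho\ge e^{-\eps}r^\nu$. Integrating \eqref{lyap} over $[t',t'+r]$ and using \eqref{drop} and \eqref{B3}, we see that the left-hand side of \eqref{local} is at most
$$Mr^{-\nu}+C\mu(r).$$
Finally, $\mu(r)\ge cr^{-2\nu}$ by \eqref{B3}. Hence $Mr^{-\nu}\le\mu(r)$ for $r\le r_0$, if $r_0$ is small enough in terms of $R$ and the structural constants. This completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t2} and Theorem \ref{t3}}\label{s3}

This section has two parts.
\begin{itemize}
\item In Subsection \ref{s31}, we apply Proposition \ref{propmain} at two different scales and obtain Theorem \ref{t2}.
\item In Subsection \ref{s32}, we deduce Theorem \ref{t3} by rescaling.
\end{itemize}

\subsection{Proof of Theorem \ref{t2}}\label{s31}

We first check that a peak of the solution carries a definite amount of mass at its own scale.

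\begin{lem}\label{lempeak}
There is a structural constant $c_2>0$ such that the following holds. Let $t_*\in(0,T)$, $U=\|u(t_*)\|_\infty$ and $\ell=1/h(U)$. Assume that $U\ge1$, $\ell\le t_*$ and $\|u(t)\|_\infty\le2U$ for all $t\le t_*$. Then there exist $t'\in[t_*-\ell,t_*]$ and $x_0\in\R^N$ such that
\begin{equation}\label{mass}
\int_{\Omega\cap\mathbf B(x_0,\sqrt\ell)}u(x,t')^2\dx\ge c_2U^2\ell^{N/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $t'=t_*-\alpha\ell$, where $\alpha\in(0,1]$ is a small structural constant. By \eqref{Hh} and $U\ge1$, we have $K(1+2Uh(2U))\le CU/\ell$. Thus \eqref{step} gives
$$\|S(\alpha\ell)u(t')\|_\infty\ge U-C\alpha U\ge\frac34U$$
if $\alpha$ is small. By the Gaussian bound \eqref{gauss}, there is a point $x_0$ such that
$$\io\Gamma(\alpha\ell,x_0-x)|u(x,t')|\dx\ge\frac U2.$$
The contribution of $\{|x-x_0|\ge\sqrt\ell\}$ is at most $2U\int_{|z|\ge\alpha^{-1/2}}\Gamma(1,z)\dd z$, which is less than $U/4$ if $\alpha$ is small. We fix such an $\alpha$. By the Cauchy--Schwarz inequality,
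$$\frac U4\le C\ell^{-N/2}\int_{\Omega\cap\mathbf B(x_0,\sqrt\ell)}|u(x,t')|\dx\le C\ell^{-N/4}\|u(t')\|_{L^2(\Omega\cap\mathbf B(x_0,\sqrt\ell))},$$
and \eqref{mass} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Fix $t_0\in[0,T)$, and choose $t_*\in[0,t_0]$ such that
$$U:=\|u(t_*)\|_\infty\ge\frac12\sup_{0\le t\le t_0}\|u(t)\|_\infty.$$
Since $\|u(t_0)\|_\infty\le2U$ and $\psi(T-t_*)\le\psi(T-t_0)$, estimate \eqref{main} will follow if we show that
\begin{equation}\label{goal}
U\le C\psi(T-t_*)+M.
\end{equation}
Let $1\le D_1\le D_2$ be structural constants, to be chosen below. By \eqref{B1}, we have $\psi(r)\le r^{-1/(p_1-1)}$ for $r\le1$. We may therefore assume that
$$U>\max\{R+1,\ \psi(t_1),\ \psi(r_0/D_2)\},$$
as \eqref{goal} is clear otherwise. Put $\ell=1/h(U)$, so that
$$U=\psi(\ell),\qquad\mu(\ell)=U^2\ell^{N/2-1},\qquad\ell<t_1,\qquad D_2\ell<r_0.$$
By \eqref{layer}, we also have $t_*>2t_1$. Lemma \ref{lempeak} provides $x_0$ and $t'\in[t_1,t_*]$ such that \eqref{mass} holds. We write $\mathcal B=\Omega\cap\mathbf B(x_0,\sqrt\ell)$, and we claim that
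\begin{equation}\label{claim}
T-t_*<2D_2\ell.
\end{equation}
Suppose that \eqref{claim} fails. Then $t'\le T-2D_2\ell$, so that Proposition \ref{propmain} applies at $(x_0,t')$, both with $r=D_2\ell$ and with $r=D_1\ell$.

\smallskip
\emph{The large scale.} Let $t\in[t',t'+D_1\ell]$. By \eqref{local} with $r=D_2\ell$ and \eqref{B2},
$$\|u(t)-u(t')\|_{L^2(\mathcal B)}^2\le D_1\ell\int_{t'}^{t'+D_2\ell}\!\!\int_{\mathcal B}(\partial_tu)^2\dx\dd s\le CD_1\ell\,\mu(D_2\ell)\le C_2D_1D_2^{-2\nu}U^2\ell^{N/2}.$$
Assume that
\begin{equation}\label{D2}
C_2D_1D_2^{-2\nu}\le\frac{c_2}4.
\end{equation}
Then \eqref{mass} and the triangle inequality give $\|u(t)\|_{L^2(\mathcal B)}^2\ge\frac{c_2}4U^2\ell^{N/2}$. Fix a structural $\eta\in(0,1]$ with $\eta^2|\mathbf B(0,1)|\le c_2/8$. Since $h$ is increasing, $z^2h(z)\ge h(\eta U)(z^2-\eta^2U^2)$ for all $z\ge0$. Moreover, $h(\eta U)\ge K^{-1}\eta^{p_2-1}/\ell$ by \eqref{Hh}. Hence
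\begin{equation}\label{persist}
\int_{\mathcal B}u^2h(|u|)\dx\ge h(\eta U)\,\frac{c_2}8\,U^2\ell^{N/2}\ge c_3\,\mu(\ell)\qquad\text{for all }t\in[t',t'+D_1\ell].
\end{equation}

\emph{The intermediate scale.} We average \eqref{persist} in time, and we use \eqref{local} with $r=D_1\ell$ and \eqref{B2}. This gives
\begin{equation}\label{contra}
c_3\,\mu(\ell)\le\frac1{D_1\ell}\int_{t'}^{t'+D_1\ell}\!\!\int_{\mathcal B}u^2h(|u|)\dx\dd t\le C\mu(D_1\ell)\le C_3D_1^{-2\nu}\mu(\ell).
\end{equation}
The constants $c_2,c_3,C_2,C_3$ are structural and do not depend on $D_1$ and $D_2$. We first choose $D_1$ such that $C_3D_1^{-2\nu}<c_3$, and then $D_2\ge D_1$ such that \eqref{D2} holds. With this choice \eqref{contra} is impossible, and \eqref{claim} is proved.

From \eqref{claim} and \eqref{B1}, we conclude that
$$U=\psi(\ell)\le\psi\Big(\frac{T-t_*}{2D_2}\Big)\le(2D_2)^{\frac1{p_1-1}}\psi(T-t_*).$$
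This gives \eqref{goal}, and hence \eqref{main}. Since $\psi(\tau)\to\infty$ as $\tau\to0$, the upper bound in \eqref{two} follows as well.

\smallskip
It remains to prove the lower bound. If $u$ blows up at time $T$, integrating \eqref{dN} gives
\begin{equation}\label{lowode}
T-t\ge\int_{\|u(t)\|_\infty}^\infty\frac{\mathrm dz}{\bar f(z)},\qquad0\le t<T.
\end{equation}
Take $\bar f(z)=K(1+zh(z))$ and $Z=\max\{1,\|u(t)\|_\infty\}$. By \eqref{Hh},
$$T-t\ge\int_Z^\infty\frac{\mathrm dz}{2Kzh(z)}\ge\frac c{h(Z)}.$$
Thus $Z\ge\psi((T-t)/c)\ge c_*\psi(T-t)$ by \eqref{B1}. This ends the proof of Theorem \ref{t2}.
\end{proof}

\subsection{Proof of Theorem \ref{t3}}\label{s32}

We shall use the following Liouville theorem, which holds for solutions of any sign. In \cite{MZ} it is formulated in similarity variables.

\begin{prop}[Merle and Zaag {\cite[Theorem 1]{MZ}}]\label{propMZ}
Let $1<p<p_S$ and $\kappa=(p-1)^{-\frac1{p-1}}$. Let $W$ be a solution of $\partial_sW=\Delta W+|W|^{p-1}W$ in $\R^N\times(-\infty,0)$ such that $|s|^{\frac1{p-1}}W$ is bounded. Then either $W\equiv0$, or $W=\pm\kappa(s_0-s)^{-\frac1{p-1}}$ for some $s_0\ge0$.
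\end{prop}

\begin{proof}[Proof of Theorem \ref{t3}]
We recall some standard properties of regularly varying functions, see \cite[Section 1.5]{BGT}. The convergence in \eqref{RV} is locally uniform in $z\in\R$, and by Karamata's theorem,
\begin{equation}\label{kar}
\lim_{|u|\to\infty}\frac{uf(u)}{F(u)}=p+1,\qquad\int_z^\infty\frac{\mathrm d\zeta}{f(\zeta)}\sim\frac z{(p-1)f(z)}\quad\text{as }z\to\infty.
\end{equation}
Also, $F(-u)\sim F(u)$ as $u\to\infty$. Write $V(\tau)=v_T(T-\tau)$, so that $\int_{V(\tau)}^\infty\mathrm d\zeta/f(\zeta)=\tau$. By \eqref{kar} and the inversion theorem for regularly varying functions, as $\tau\to0$,
\begin{equation}\label{V}
\frac{\tau f(V(\tau))}{V(\tau)}\to\kappa^{p-1},\qquad\frac{V(\lambda\tau)}{V(\tau)}\to\lambda^{-\frac1{p-1}}\quad\text{locally uniformly in }\lambda>0.
\end{equation}
By Lemma \ref{lemmodel}, Theorem \ref{t2} applies. Hence $\|u(t)\|_\infty\to\infty$, and there is $C_4$ such that $\|u(t)\|_\infty\le C_4V(T-t)$ for $t$ close to $T$.

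\smallskip
\emph{Lower bound.} The function $\bar f(z)=1+\max_{|\zeta|\le z}|f(\zeta)|$ is equivalent to $f(z)$ as $z\to\infty$. So \eqref{lowode} gives $\|u(t)\|_\infty\ge V\big((1+o(1))(T-t)\big)$. By \eqref{V}, we get $\liminf_{t\to T}\|u(t)\|_\infty/v_T(t)\ge1$.

\smallskip
\emph{Upper bound.} Let $t_n\to T$, $\tau_n=T-t_n$ and $\lambda_n=V(\tau_n)$. Pick $x_n\in\Omega$ such that $|u(x_n,t_n)|\ge\|u(t_n)\|_\infty-1$, and define
$$W_n(y,s)=\frac\kappa{\lambda_n}u(x_n+\sqrt{\tau_n}\,y,\,T+\tau_ns),\qquad y\in\Omega_n=\frac{\Omega-x_n}{\sqrt{\tau_n}},\quad-\frac T{\tau_n}<s<0.$$
Then $W_n$ vanishes on $\partial\Omega_n$ and solves $\partial_sW_n=\Delta W_n+f_n(W_n)$, where
$$f_n(z)=\kappa\,\frac{\tau_nf(\lambda_n)}{\lambda_n}\,\frac{f(\lambda_nz/\kappa)}{f(\lambda_n)}\longrightarrow|z|^{p-1}z$$
locally uniformly, by \eqref{RV} and \eqref{V}. On each compact interval of $(-\infty,0)$, \eqref{V} also gives $|W_n(y,s)|\le2\kappa C_4|s|^{-\frac1{p-1}}$ for $n$ large.

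Along a subsequence, $\Omega_n$ converges smoothly on compact sets to a set $H$, which is either $\R^N$ or a half-space with $0\in\overline H$. By the interior and boundary parabolic $L^q$ estimates \cite[Chapter IV]{LSU}, the functions $W_n$, extended by $0$ outside $\Omega_n$, are locally equicontinuous. A further subsequence converges locally uniformly to a function $W$ which solves $\partial_sW=\Delta W+|W|^{p-1}W$ in $H\times(-\infty,0)$, vanishes on $\partial H$, and satisfies $|W|\le2\kappa C_4|s|^{-\frac1{p-1}}$. If $H$ is a half-space, we extend $W|_H$ by odd reflection to a solution in $\R^N\times(-\infty,0)$.

In both cases, Proposition \ref{propMZ} gives $|W(0,-1)|\le\kappa$. Therefore, along this subsequence,
$$\lim_{n\to\infty}\frac{\|u(t_n)\|_\infty}{v_T(t_n)}=\frac{|W(0,-1)|}\kappa\le1.$$
Since the sequence $(t_n)$ was arbitrary, Theorem \ref{t3} is proved.
\end{proof}

\appendix

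\section{The linear problem}\label{appA}

Let $\mathcal A$ be the nonnegative self-adjoint operator in $L^2(\Omega)$ associated with the form $\io A\nabla u\cdot\nabla v\dx$ on $H_0^1(\Omega)$, and let $S(t)=e^{-t\mathcal A}$. We recall the Gaussian estimate of Aronson, in the form given in \cite[Chapters 1 and 3]{D}. For any open set $\Omega$, the operator $S(t)$ has a kernel $G$ such that $\io G(t,x,x')\dd x'\le1$ and
\begin{equation}\label{gauss}
0\le G(t,x,x')\le\Gamma(t,x-x'),\qquad\Gamma(t,z)=Ct^{-N/2}e^{-|z|^2/(Ct)},
\end{equation}
where $C$ depends only on $N$ and $K$. Through this kernel, $S(t)$ acts as a contraction semigroup on $L^\infty(\Omega)$.

The next lemma is standard. We prove it because $\Omega$ is rough and the data do not decay. Fix $x_0\in\R^N$, let $\omega(x)=e^{-|x-x_0|}$, and denote by $\|\cdot\|_\omega$ the norm of $L^2_\omega=L^2(\Omega,\omega\dx)$.

\begin{lem}\label{lemlin}
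Let $0<T'<\infty$, $u_0\in L^\infty(\Omega)$, $g\in L^\infty(\Omega\times(0,T'))$ and
$$u(t)=S(t)u_0+\int_0^tS(t-s)g(s)\dd s.$$
Let $J=[t_0,T']$ with $0<t_0<T'$. Then $u\in H^1(J;L^2_\omega)$, $\nabla u\in C(J;L^2_\omega)$, and
\begin{equation}\label{smooth}
\sup_{0<t\le T'}\big(\|u\|_\omega^2+t\|\nabla u\|_\omega^2\big)+\int_0^{T'}\!t\|\partial_tu\|_\omega^2\dd t\le C(K,T')\Big(\|u_0\|_\omega^2+\int_0^{T'}\!\|g\|_\omega^2\dd t\Big).
\end{equation}
Let $\chi\in C^1(J;W^{1,\infty}(\R^N))$ be such that $(|\chi|+|\nabla\chi|+|\partial_t\chi|)/\omega$ is bounded. Then $\io|\nabla u|_A^2\chi\dx$ is absolutely continuous on $J$, and for a.e.\ $t\in J$,
\begin{align}
\io u\,\partial_tu\,\chi\dx&=\io\big(ug-|\nabla u|_A^2\big)\chi\dx-\io u\,A\nabla u\cdot\nabla\chi\dx,\label{id1}\\
\frac12\ddt\io|\nabla u|_A^2\chi\dx&=\io(g-\partial_tu)\partial_tu\,\chi\dx-\io\partial_tu\,A\nabla u\cdot\nabla\chi\dx\nonumber\\
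&\quad+\frac12\io|\nabla u|_A^2\,\partial_t\chi\dx.\label{id2}
\end{align}
\end{lem}

\begin{proof}
Assume first that $u_0$ and $g$ are square integrable. By the spectral theorem, $u\in C([0,T'];L^2)$, $u$ belongs to $X=H^1(J;L^2)\cap L^2(J;D(\mathcal A))$, and $\mathcal Au=g-\partial_tu$. Recall that $X$ embeds continuously in $C(J;H_0^1)$ and that $C^1(J;D(\mathcal A))$ is dense in $X$.

For $w\in D(\mathcal A)$ and $v\in H_0^1(\Omega)$, we have $\chi v\in H^1_0(\Omega)$, and thus
\begin{equation}\label{ibp}
\io(\mathcal Aw)v\chi\dx=\io(A\nabla w\cdot\nabla v)\chi\dx+\io v\,A\nabla w\cdot\nabla\chi\dx.
\end{equation}
The choice $w=v=u(t)$ gives \eqref{id1}. If $w\in C^1(J;D(\mathcal A))$, the choice $v=\partial_tw$ gives
$$\frac12\ddt\io|\nabla w|_A^2\chi\dx=\io\Big((\mathcal Aw)\partial_tw\,\chi-\partial_tw\,A\nabla w\cdot\nabla\chi+\frac12|\nabla w|_A^2\partial_t\chi\Big)\dx.$$
After integration in time, this identity extends by density to all $w\in X$. Taking $w=u$, we get \eqref{id2}.

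Now take $\chi=\omega$. Since $|\nabla\omega|\le\omega$, the two identities and Young's inequality give
\begin{align*}
\ddt\|u\|_\omega^2+K^{-1}\|\nabla u\|_\omega^2&\le C\|u\|_\omega^2+\|g\|_\omega^2,\\
\ddt\io|\nabla u|_A^2\omega\dx+\|\partial_tu\|_\omega^2&\le C\big(\|\nabla u\|_\omega^2+\|g\|_\omega^2\big).
\end{align*}
By Gronwall's lemma, the first inequality bounds $\sup_t\|u\|_\omega^2+\int_0^{T'}\|\nabla u\|_\omega^2\dd t$ by the right-hand side of \eqref{smooth}. We multiply the second one by $t-t_0$, integrate from $t_0$, and let $t_0\to0$. This proves \eqref{smooth}.

In the general case, let $u_n$ correspond to the data $u_0\mathbf 1_{\mathbf B(0,n)}$ and $g\mathbf 1_{\mathbf B(0,n)}$. By dominated convergence, these data converge in the weighted norms, and $u_n(t)\to u(t)$ a.e.\ for each $t$. Applying \eqref{smooth} to differences, we see that $u_n\to u$ in $H^1(J;L^2_\omega)$ and $\nabla u_n\to\nabla u$ in $C(J;L^2_\omega)$. We can then pass to the limit in \eqref{smooth} and in the time-integrated forms of \eqref{id1} and \eqref{id2}.
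\end{proof}

\section{Some elementary lemmas}\label{appB}

We first list the properties of the functions $\psi$, $\mu$ and $m$ defined in \eqref{psi}, \eqref{mu} and \eqref{m}.

\begin{lem}
For $0<r\le r'$, we have
\begin{gather}
\Big(\frac{r'}{Kr}\Big)^{\frac1{p_2-1}}\le\frac{\psi(r)}{\psi(r')}\le\Big(\frac{r'}r\Big)^{\frac1{p_1-1}},\label{B1}\\
\mu(r')\le C\Big(\frac r{r'}\Big)^{2\nu}\mu(r),\label{B2}\\
cr^{-\nu}\le r^\nu\mu(r)\le m(r)\le2r^\nu\mu(r),\qquad\int_r^1m(z)\frac{\mathrm dz}z\le Cm(r),\qquad\text{if }r\le1,\label{B3}\\
c\,m(r)\le m(r')\le Cm(r),\qquad\text{if }r'\le2r.\label{B4}
\end{gather}
Moreover, for all $z\ge0$, $\tau>0$ and $B>0$,
\begin{gather}
z^2h(z)\ge\frac{\psi(\tau)^2}\tau\Big[\Big(\frac z{\psi(\tau)}\Big)^{p_1+1}-1\Big],\label{B5}\\
\frac{Bz^2}\tau\le z^2h(z)+\Big(1+B^{\frac{p_1+1}{p_1-1}}\Big)\frac{\psi(\tau)^2}\tau.\label{B6}
\end{gather}
\end{lem}

\begin{proof}
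Inequality \eqref{B1} is \eqref{Hh} with $z=\psi(r')$ and $\lambda=\psi(r)/\psi(r')$. It implies \eqref{B4}. It also implies \eqref{B2}, because $\frac2{p_2-1}-\frac N2+1=2\nu$.

Let $r\le1$. Then $\psi(r)\ge\psi(1)=1$, so that $r^{N/2}\le\mu(r)$ and $m(r)\le2r^\nu\mu(r)$. Since $\mu(1)=1$, \eqref{B2} gives $\mu(r)\ge cr^{-2\nu}$, as well as
$$\int_r^1m(z)\frac{\mathrm dz}z\le Cr^{2\nu}\mu(r)\int_r^1z^{-\nu-1}\dd z\le Cr^\nu\mu(r).$$
This proves \eqref{B3}.

If $z\le\psi(\tau)$, then \eqref{B5} is trivial. Otherwise it follows from \eqref{Hh}, which gives $h(z)\ge(z/\psi(\tau))^{p_1-1}/\tau$. Finally, for $\zeta\ge0$ we have $B\zeta^2\le\zeta^{p_1+1}+B^{\frac{p_1+1}{p_1-1}}$, as one sees by comparing $\zeta^{p_1-1}$ with $B$. Taking $\zeta=z/\psi(\tau)$ and using \eqref{B5}, we obtain \eqref{B6}.
\end{proof}

The last lemma shows that the model case falls within our assumptions.

\begin{lem}\label{lemmodel}
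Let $f\in C(\R)$ be such that $F(u)>0$ for large $|u|$, $F(u)/F(-u)$ stays between two positive constants as $u\to\infty$, and \eqref{model} holds. Then \eqref{Hh}--\eqref{AR} hold for suitable $h$, $p_1$, $p_2$ and $K$. Furthermore, $v_T(t)/\psi(T-t)$ stays between two positive constants as $t\to T$.
\end{lem}

\begin{proof}
Choose $1<p_1\le p_2<p_S$ and $z_0\ge1$ such that
$$0<(p_1+1)F(u)\le uf(u)\le(p_2+1)F(u)\qquad\text{for }|u|\ge z_0.$$
Define
$$h(z)=z^{p_1-1}\quad\text{for }0\le z\le z_0,\qquad h(z)=\frac{z_0^{p_1+1}F(z)}{F(z_0)z^2}\quad\text{for }z\ge z_0.$$
Then $h$ is continuous, $h(1)=1$, and $p_1-1\le zh'(z)/h(z)\le p_2-1$ for $z\ne0,z_0$. Integrating, we get \eqref{Hh}. For $|u|\ge z_0$, the three quantities $uf(u)$, $F(u)$ and $u^2h(|u|)$ are comparable. Hence \eqref{Hf} and \eqref{AR} hold if $K$ is large.

For $t$ close to $T$, the number $T-t=\int_{v_T(t)}^\infty\mathrm dz/f(z)$ is comparable to $\int_{v_T(t)}^\infty\mathrm dz/(zh(z))$, and therefore to $1/h(v_T(t))$, by \eqref{Hh}. The last assertion now follows from \eqref{B1}.
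\end{proof}

\end{document}
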